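\documentclass{amsart}
\usepackage{amssymb}
\usepackage{amsmath}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}
\numberwithin{table}{section}

\newcommand{\ZZ}{\mathbb Z}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\RR}{\mathbb R}
\newcommand{\HH}{\mathbb H}
\newcommand{\AAA}{\mathcal A}
\newcommand{\CCC}{\mathcal C}
\newcommand{\DDD}{\mathcal D}
\newcommand{\GGG}{\mathcal G}
\newcommand{\PPP}{\mathcal P}
\newcommand{\bv}{\mathbf v}
\newcommand{\Aut}{\mathrm{Aut}}
\newcommand{\OG}{\mathrm{O}}
\newcommand{\Spin}{\mathrm{Spin}}
\newcommand{\Mon}{\mathrm{Mon}}
\newcommand{\MonH}{\mathrm{Mon}_{\mathrm{Hdg}}}
\newcommand{\ADE}{\mathrm{ADE}}
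\newcommand{\disc}{\operatorname{disc}}
\newcommand{\pr}{\operatorname{pr}}
\newcommand{\intf}[1]{\langle #1\rangle}
\newcommand{\set}[2]{\{\,#1\mid #2\,\}}

\begin{document}

\title[Orbits of rational curves and birational models]
{Orbits of rational curves on $K3$ surfaces and birational models of hyperk\"ahler manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $X$ be a complex projective $K3$ surface of Picard number $\rho$.
We show that, with finitely many N\'eron--Severi lattices excepted,
two $\ADE$-configurations of $\mu\ne\rho-2$ smooth rational curves on $X$
lie in one orbit of $\Aut(X)$ whenever they are related by a Hodge isometry preserving the positive cone.
For $\rho\ge 13$, this gives a formula for the number of orbits of smooth rational curves.

The method also applies in higher dimensions.
We prove that birational projective hyperk\"ahler manifolds of Picard number at least $3$ are isomorphic,
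with finitely many N\'eron--Severi lattices excepted in each deformation class.
We also prove that the number of bimeromorphic models of a hyperk\"ahler manifold with $b_2\ge 5$
is bounded in terms of its deformation class.
The main tool is the spectral gap of congruence subgroups.
\end{abstract}
\keywords{K3 surface, automorphism group, hyperk\"ahler manifold, lattice, spectral gap}
\maketitle

\section{Introduction}

\subsection{Main results}
Let $X$ be a complex projective $K3$ surface with N\'eron--Severi lattice $S_X$ of rank $\rho$.
We fix an $\ADE$-type $\tau$ and a numbering of the $\mu$ nodes of its Dynkin diagram.
A \emph{configuration of type $\tau$} is a sequence $\CCC=(C_1,\dots,C_\mu)$
of smooth rational curves on $X$ whose dual graph is this numbered diagram.
Two configurations are \emph{Hodge equivalent} if one is mapped to the other
by a Hodge isometry of $H^2(X,\ZZ)$ that preserves the positive cone.
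Configurations in the same $\Aut(X)$-orbit are Hodge equivalent.
Hodge equivalence is an arithmetic condition,
whereas the orbits of $\Aut(X)$ depend on the shape of the nef cone.
For the Ap\'ery--Fermi $K3$ surface, Shimada~\cite{ShimadaAF}
found these orbits for $\mu\le 4$ by a machine computation of the faces of that cone.

In this paper, we show that the two equivalence relations coincide as soon as the discriminant of $S_X$ is large.
We write $\disc L$ for the absolute value of the discriminant of a lattice $L$, and put
\[
\Delta(\rho,B):=(10^6\rho^3B)^{\rho}.
\]
Only finitely many integral lattices of a given rank have discriminant below a given bound.

\begin{theorem}\label{thm:K3}
{\rm (1)} Suppose that $\disc S_X>\Delta(\rho,2)$ and $\mu\ne\rho-2$.
Then two configurations of type $\tau$ lie in the same $\Aut(X)$-orbit if and only if they are Hodge equivalent.

{\rm (2)} There is an absolute constant $c$ such that, for every $X$ and every $\tau$,
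each Hodge equivalence class of configurations is a union of at most $c$ orbits of $\Aut(X)$.
\end{theorem}

Let $A_X:=S_X^\vee/S_X$ be the discriminant group, with its quadratic form $q\colon A_X\to\QQ/2\ZZ$.
The \emph{glue group} of a configuration records which rational combinations of the $C_i$ belong to $S_X^\vee$,
together with their classes in $A_X$ (see Definition~\ref{def:glue}).

\begin{corollary}\label{cor:glue}
Suppose that $\rho-\mu\ge 12$.
Then the number of $\Aut(X)$-orbits of configurations of type $\tau$ is bounded by an absolute constant.
If moreover $\disc S_X>\Delta(\rho,2)$, then two configurations of type $\tau$
are related by a symplectic automorphism if and only if they have the same glue group.
\end{corollary}

\begin{corollary}\label{cor:rats}
Suppose that $\rho\ge 13$ and $\disc S_X>\Delta(\rho,2)$. We put
\[
Q_X:=\set{a\in A_X}{2a=0,\;\; q(a)=-1/2 \bmod 2\ZZ}.
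\]
Then the number of $\Aut(X)$-orbits of smooth rational curves on $X$ is
\[
1+|Q_X/\Aut(X)|.
\]
In particular, the action on smooth rational curves is transitive
if and only if $\intf{-2}$ is not an orthogonal summand of $S_X$.
\end{corollary}

Next we turn to higher dimensions.
By a \emph{hyperk\"ahler manifold} we mean a compact irreducible holomorphic symplectic manifold $X$.
We equip $S_X:=H^{1,1}(X,\ZZ)$ with the Beauville--Bogomolov--Fujiki form, and denote its rank by $\rho$.
A \emph{model} of $X$ is an isomorphism class of hyperk\"ahler manifolds bimeromorphic to $X$.
The K\"ahler cone of $X$ is bounded by hyperplanes orthogonal to the so-called MBM classes.
If $b_2(X)\ge5$, the primitive MBM classes have square-norm at least $-B$,
where the positive integer $B$ depends only on the deformation class~\cite{AV20}.
These facts are recalled in Section~\ref{subsec:Kahler}.

\begin{theorem}\label{thm:HK}
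Let $X$ be a projective hyperk\"ahler manifold with $\rho\ge3$ and $\disc S_X>\Delta(\rho,B)$.

{\rm (1)} Every hyperk\"ahler manifold birational to $X$ is isomorphic to $X$.

{\rm (2)} Suppose that $\rho\ge4$.
Then each orbit of the Hodge monodromy group on the primitive MBM classes in $S_X$
contains exactly one $\Aut(X)$-orbit of inward normal vectors of walls of the ample cone.
\end{theorem}

\begin{theorem}\label{thm:models}
For each deformation class of hyperk\"ahler manifolds with $b_2\ge5$,
there is a constant $c$ such that every member of the class, projective or not, has at most $c$ models.
\end{theorem}

Theorem~\ref{thm:HK} turns the birational Torelli theorem into a biregular one.
For example, we have the following.

\begin{corollary}\label{cor:Torelli}
Suppose that $n=2$ or that $n-1$ is a prime power.
Let $X$ be a projective manifold of $K3^{[n]}$-type with $\rho\ge3$ and
$\disc S_X>\Delta(\rho,\,2(n-1)^2(n+3))$.
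Then a manifold $Y$ of $K3^{[n]}$-type is isomorphic to $X$
if and only if $H^2(Y,\ZZ)$ is Hodge isometric to $H^2(X,\ZZ)$.
\end{corollary}

All of these results rest on the following theorem, whose terms are defined in Section~\ref{subsec:chambers}.
The reflections in the vectors of $\Sigma$ are not required to preserve $L$.

\begin{theorem}\label{thm:main}
Let $L$ be a hyperbolic lattice of rank $\rho\ge3$,
and let $\Sigma$ be a set of vectors $v\in L$ satisfying $-B\le\intf{v,v}<0$.
Let $\Gamma$ be a congruence subgroup of $\Spin(L\otimes\QQ)$ that preserves $\Sigma$.
If $\disc L>\Delta(\rho,B)$, then $\Gamma$ acts transitively on the set of $\Sigma$-chambers.
\end{theorem}

The idea of the proof is as follows.
When $\disc L$ is large, the vectors of $\Sigma$ whose hyperplanes pass near a given point cannot span $L\otimes\RR$.
This forces every chamber to widen in most directions, so that a random step of suitable length rarely leaves it.
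By the spectral gap, a subset of the quotient of the hyperbolic space by $\Gamma$ that is so hard to leave
has more than half of the total volume.
Hence there is room for only one orbit of chambers.

The restriction $\mu\ne\rho-2$ in Theorem~\ref{thm:K3} and the restriction $\rho\ge3$ in Theorem~\ref{thm:HK} cannot be removed.
Some condition on the discriminant is also needed, as the Ap\'ery--Fermi $K3$ surface shows.
See Section~\ref{sec:examples}.
The bound $\Delta(\rho,B)$ has not been optimized,
and we neither list the exceptional lattices nor compute the constants $c$.

\subsection{Previous studies}
In 1985, Sterk~\cite{Sterk} proved that the automorphism group of a $K3$ surface
has finitely many orbits on smooth rational curves.
The orbits have since been computed on individual surfaces
by the method of Borcherds~\cite{Borcherds} and Kondo~\cite{Kondo};
see Shimada~\cite{Shimada2016},~\cite{ShimadaAF}.
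In 2025, Brandhorst and Gonz\'alez-Alonso~\cite{BGA}
obtained a closed formula for the number of orbits of smooth rational curves on an Enriques surface.

In 1984, Debarre~\cite{Debarre} found bimeromorphic hyperk\"ahler manifolds that are not isomorphic.
Accordingly, the Torelli theorem of Verbitsky~\cite{Verbitsky} and Markman~\cite{Markman}
recovers only the bimeromorphic class from the Hodge structure and the monodromy.
Markman and Yoshioka~\cite{MY} proved that a projective hyperk\"ahler manifold has finitely many models,
assuming a bound on wall classes that Amerik and Verbitsky~\cite{AV17},~\cite{AV20} established for $b_2\ge5$.
These proofs work with one manifold at a time and give no bound that is uniform in the deformation class.
Exact counts are known in examples.
For instance, Brooke, Frei, Marquand, and Qin~\cite{BFMQ}
found fourfolds of Picard number $3$ with five and with eight models.

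Two ideas in our proof come from the theory of arithmetic reflection groups.
Bounding a discriminant by the Gram matrix of walls that lie close together
is the basis of Nikulin's method of narrow parts~\cite{Nikulin80}.
The spectral gap was used to prove finiteness theorems by Long, Maclachlan, and Reid~\cite{LMR}
and by Agol, Belolipetsky, Storm, and Whyte~\cite{ABSW}.
Those works concern chambers of finite volume.
Their finiteness theorems were recently applied to hyperk\"ahler manifolds
with finite birational automorphism group in~\cite{ASV} and~\cite{DORV}.
The chambers in Theorem~\ref{thm:main} have infinite volume.
The new step is Proposition~\ref{prop:step}, which lets the two ideas be combined for such chambers.

\subsection{Plan of this paper}
In Section~\ref{sec:chambers}, we prove Theorem~\ref{thm:main}.
In Section~\ref{sec:corners}, we extend it to faces of chambers,
and derive a bound that holds without any assumption on the discriminant.
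Section~\ref{sec:K3} contains the proofs of the results on $K3$ surfaces,
and Section~\ref{sec:HK} those of the results on hyperk\"ahler manifolds.
In Section~\ref{sec:examples}, we compare our results with the computation in~\cite{ShimadaAF},
and give counterexamples in the excluded ranks.

\section{Chambers of a hyperbolic lattice}\label{sec:chambers}
After fixing terminology in Section~\ref{subsec:chambers},
we recall the spectral gap in Section~\ref{subsec:gap},
and study the shape of a chamber near a point in Section~\ref{subsec:near}.
These are combined in Section~\ref{subsec:proofmain}.

\subsection{Chambers and congruence subgroups}\label{subsec:chambers}
A \emph{lattice} is a free $\ZZ$-module $L$ of finite rank with a non-degenerate symmetric bilinear form with values in $\QQ$.
It is \emph{integral} if the values are in $\ZZ$, and \emph{hyperbolic} if its signature is $(1,\rho-1)$ with $\rho\ge1$.
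Isometries act from the right.

Let $L$ be hyperbolic.
We fix a \emph{positive cone} $\PPP_L$, that is, a connected component of $\set{x\in L\otimes\RR}{\intf{x,x}>0}$.
Then $\HH_L:=\set{x\in\PPP_L}{\intf{x,x}=1}$ is a hyperbolic space of dimension $\rho-1$.
For $x\in\HH_L$, the quadratic form
\begin{equation}\label{eq:Ex}
E_x(v):=2\intf{x,v}^2-\intf{v,v}
\end{equation}
is positive-definite, and its determinant on $L$ is $\disc L$.

We put
\[
\Sigma_B(L):=\set{v\in L}{-B\le\intf{v,v}<0}.
\]
Let $\Sigma$ be a subset of $\Sigma_B(L)$.
By~\eqref{eq:Ex}, only finitely many $v\in\Sigma$ have $|\intf{x,v}|$ below a given bound, locally uniformly in $x$.
Hence the hyperplanes $(v)^\perp:=\set{x\in\PPP_L}{\intf{x,v}=0}$ with $v\in\Sigma$ form a locally finite family.
A \emph{$\Sigma$-chamber} is a connected component of the complement of their union in $\PPP_L$.
Since $\PPP_L$ is convex, a chamber is determined by the signs that the functions $\intf{\,\cdot\,,v}$ take on it.

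Let $V$ be a non-degenerate quadratic space over $\QQ$.
A \emph{congruence subgroup of $\Spin(V)$} is the intersection of the group of rational points of $\Spin(V)$
with a compact open subgroup of the group of finite adelic points.
It acts on $V$ by isometries.
The stabilizer of a lattice of full rank in $V$ is an example.
If $V'\subset V$ is a non-degenerate subspace, then $\Spin(V')$ is a subgroup of $\Spin(V)$ acting trivially on $V'^\perp$,
and it meets each congruence subgroup of $\Spin(V)$ in a congruence subgroup of $\Spin(V')$.

Suppose that $\rho\ge3$.
Then the group of real points of $\Spin(L\otimes\QQ)$ is connected, and hence preserves $\PPP_L$.
For a congruence subgroup $\Gamma$, the quotient $\HH_L/\Gamma$ has finite volume.
We normalize this volume to be $1$.

\subsection{The spectral gap}\label{subsec:gap}
We use two known results.
\begin{enumerate}
\item[(S1)] (Burger--Sarnak~\cite[Theorem~1.1]{BS}; see also~\cite[Section~2.3]{BC}.)
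Let $\mathbf H\subset\mathbf G$ be semisimple groups over $\QQ$, and let $\Gamma$ be a congruence subgroup of $\mathbf G$.
Then the restriction of $L^2(\mathbf G(\RR)/\Gamma)$ to $\mathbf H(\RR)$ is weakly contained
in the direct sum of the representations $L^2(\mathbf H(\RR)/\Gamma')$,
where $\Gamma'$ runs through the congruence subgroups of $\mathbf H$.
\item[(S2)] (Selberg~\cite{Selberg}, and its extension by the Jacquet--Langlands correspondence~\cite{Vigneras}.)
Let $\mathbf H$ be the norm-one group of an indefinite quaternion algebra over $\QQ$.
Then the spectrum of the Laplacian on the quotient of the hyperbolic plane by any congruence subgroup of $\mathbf H$
is contained in $\{0\}\cup[3/16,\infty)$.
\end{enumerate}
For $T>0$ and a function $\phi$ on $\HH_L$, let $(M_T\phi)(x)$ be the mean of $\phi$ over the sphere of radius $T$ with center $x$.
The operator $M_T$ is self-adjoint on $L^2(\HH_L/\Gamma)$ and fixes the constants.
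The next proposition is a standard consequence of (S1) and (S2).
We include the derivation because we need it for spin groups.

\begin{proposition}\label{prop:gap}
Suppose that $\rho\ge3$, and let $\Gamma$ be a congruence subgroup of $\Spin(L\otimes\QQ)$.
If $\phi\in L^2(\HH_L/\Gamma)$ has mean zero, then
\[
|(M_T\phi,\phi)|\le 2e^{-T/4}\,\|\phi\|^2.
\]
\end{proposition}

\begin{proof}
Let $V_0\subset L\otimes\QQ$ be a subspace of signature $(1,2)$.
We put $\mathbf G:=\Spin(L\otimes\QQ)$ and $\mathbf H:=\Spin(V_0)$.
Then $\mathbf H$ is a group as in (S2).
Choose $x_0\in\HH_L\cap(V_0\otimes\RR)$, and $a\in\mathbf H(\RR)$ moving $x_0$ by the distance $T$.
We regard $\phi$ as a vector of $L^2(\mathbf G(\RR)/\Gamma)$ fixed by the stabilizer of $x_0$.
Then $(M_T\phi,\phi)$ is the diagonal matrix coefficient of $\phi$ at $a$.

By the Howe--Moore theorem~\cite{HM}, the only $\mathbf H(\RR)$-invariant vectors are the constants.
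Hence, by (S1) and (S2), this coefficient is the integral of the spherical functions
\[
\omega_s(T)=\frac1\pi\int_0^\pi\Bigl(e^{T}\cos^2\frac\theta2+e^{-T}\sin^2\frac\theta2\Bigr)^{-s}d\theta
\]
of the hyperbolic plane against a positive measure of mass $\|\phi\|^2$,
supported on the parameters with $s(1-s)\ge3/16$.
These parameters satisfy $1/4\le\operatorname{Re}s\le3/4$.
We have $|\omega_s(T)|\le\omega_{\operatorname{Re}s}(T)$,
and for real $s$ the function $s\mapsto\omega_s(T)$ is convex and symmetric about $1/2$.
Since $\cos(\theta/2)\ge1-\theta/\pi$, we obtain
\[
|\omega_s(T)|\le\omega_{1/4}(T)\le\frac{e^{-T/4}}{\pi}\int_0^\pi\Bigl(1-\frac\theta\pi\Bigr)^{-1/2}d\theta=2e^{-T/4}.\qedhere
\]
\end{proof}

\subsection{The hyperplanes near a point}\label{subsec:near}
Let $L$ and $\Sigma$ be as in Theorem~\ref{thm:main}, with $\disc L>\Delta(\rho,B)$.
We may assume that $\Sigma\ne\emptyset$.
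We put $\Sigma_1:=\set{\pm v/\sqrt B}{v\in\Sigma}$, so that $-1\le\intf{v,v}<0$ for $v\in\Sigma_1$.
We define $r>0$ by
\[
e^{2r}=100\rho.
\]
For $x\in\HH_L$, we put
\[
\delta(x):=\min_{v\in\Sigma_1}|\intf{x,v}|.
\]
The function $\delta$ is continuous, and is positive on every chamber.
We say that $v\in\Sigma_1$ is \emph{near} $x$ if $|\intf{x,v}|\le\sinh3r$.

\begin{lemma}\label{lem:span}
The vectors near $x$ do not span $L\otimes\RR$.
\end{lemma}

\begin{proof}
If $v$ is near $x$, then $E_x(v)\le2\sinh^23r+1=\cosh6r<10^6\rho^3$.
Suppose that $\rho$ such vectors $v_i$ are linearly independent.
Then the vectors $\sqrt B\,v_i$ generate a sublattice of finite index in $L$,
and Hadamard's inequality for $E_x$ gives $\disc L<(10^6\rho^3B)^\rho$.
This is a contradiction.
\end{proof}

A \emph{direction} at $x$ is a vector $\xi$ with $\intf{x,\xi}=0$ and $\intf{\xi,\xi}=-1$.
We give the sphere of directions its invariant probability measure, and put
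\[
x_\xi:=x\cosh2r+\xi\sinh2r.
\]
The points $x_\xi$ form the sphere of radius $2r$ with center $x$.

\begin{proposition}\label{prop:step}
Let $D$ be a $\Sigma$-chamber, and let $D^\circ$ be the open subset of $D\cap\HH_L$ defined by $\delta(x)>\sinh r$.

{\rm (1)} The set $D^\circ$ is nonempty.

{\rm (2)} For every $x\in D^\circ$, the set of directions $\xi$ with $x_\xi\in D^\circ$ has measure at least $3/4$.
\end{proposition}

\begin{proof}
Let $x$ be a point of $D\cap\HH_L$, and let $t>0$ satisfy $\sinh t\le\delta(x)$.
We estimate $\intf{x_\xi,v}$ for the vectors $v\in\Sigma_1$ with $\alpha:=\intf{x,v}>0$.
If all of these numbers are positive, then $x_\xi\in D$, and $\delta(x_\xi)$ is their minimum.
For $y$ in the negative-definite space $x^\perp$, we write $|y|:=\sqrt{-\intf{y,y}}$.

Suppose first that $v$ is not near $x$. Then $\alpha=\sinh t'$ with $t'>3r$.
Since $|v-\alpha x|^2\le\alpha^2+1=\cosh^2t'$, we have for every $\xi$
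\begin{equation}\label{eq:far}
\intf{x_\xi,v}\ge\sinh t'\cosh2r-\cosh t'\sinh2r=\sinh(t'-2r)>\sinh r.
\end{equation}
If no vector is near $x$, then $x_\xi\in D^\circ$ for every $\xi$, and there is nothing more to prove for this $x$.

Suppose that some vector is near $x$.
By Lemma~\ref{lem:span}, there is a vector $u\ne0$ orthogonal to all vectors near $x$.
Since $\delta(x)>0$, it is not proportional to $x$.
After scaling, we have $u=\kappa x+w$, where $\kappa\in\RR$ and $w$ is a direction at $x$.
Let $v$ be near $x$ with $\alpha>0$. Then $\intf{w,v}=-\kappa\alpha$, and hence
\[
v=\alpha\,(x+\kappa w+v'),\qquad\text{where}\quad\intf{x,v'}=\intf{w,v'}=0.
\]
From $\intf{v,v}\ge-1$ and $\alpha\ge\sinh t$, we obtain
\[
\kappa^2+|v'|^2\le1+\alpha^{-2}\le\coth^2t.
\]
Therefore there is an angle $\theta_0\in[0,\pi]$, \emph{independent of $v$}, such that
\[
\kappa=\coth t\,\cos\theta_0\qquad\text{and}\qquad|v'|\le\coth t\,\sin\theta_0.
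\]
Let $\theta\in[0,\pi]$ be the angle between $\xi$ and $w$.
Then $\xi=w\cos\theta+\xi'$, where $\xi'$ is orthogonal to $x$ and $w$, and $|\xi'|=\sin\theta$. It follows that
\[
\intf{\xi,v}=\alpha\,(-\kappa\cos\theta+\intf{\xi',v'})\ge-\alpha\coth t\,\cos(\theta-\theta_0).
\]
Thus every such $v$ satisfies
\begin{equation}\label{eq:near}
\intf{x_\xi,v}\ge\alpha\,\bigl(\cosh2r-\sinh2r\,\coth t\,\cos(\theta-\theta_0)\bigr).
\end{equation}

We prove (1).
One of the two directions $\xi=\pm w$ satisfies $\cos(\theta-\theta_0)\le0$.
For this direction, the right-hand side of~\eqref{eq:near} is at least $2\alpha$.
Together with~\eqref{eq:far}, this shows that $x_\xi\in D$, and that either $x_\xi\in D^\circ$ or $\delta(x_\xi)\ge2\delta(x)$.
After finitely many such steps, we reach a point of $D^\circ$.

We prove (2). Now we can take $t=r$, and~\eqref{eq:near} becomes
\[
\intf{x_\xi,v}\ge\alpha\,\Bigl(4\cosh^2r\,\sin^2\frac{\theta-\theta_0}{2}-1\Bigr).
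\]
We have $4\cosh^2r>100\rho$. If $|\theta-\theta_0|\ge0.3/\sqrt\rho$, then
\[
\sin^2\frac{\theta-\theta_0}{2}\ge\Bigl(0.99\cdot\frac{0.15}{\sqrt\rho}\Bigr)^2>\frac1{50\rho},
\]
and hence $\intf{x_\xi,v}\ge\alpha>\sinh r$.
Together with~\eqref{eq:far}, this gives $x_\xi\in D^\circ$.

It remains to measure the other directions.
We put $I_k:=\int_0^\pi\sin^k\theta\,d\theta$.
The angle $\theta$ has the density $\sin^{\rho-3}\theta/I_{\rho-3}$.
Since $I_k^2\ge I_kI_{k+1}=2\pi/(k+1)$, this density is at most $\sqrt{\rho/2\pi}$.
Hence the directions with $|\theta-\theta_0|<0.3/\sqrt\rho$ have measure at most $0.6/\sqrt{2\pi}<1/4$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:main}}\label{subsec:proofmain}
Let $D$ be a $\Sigma$-chamber, and let $\chi$ be the characteristic function of the union of the $\Gamma$-translates of $D^\circ$.
We regard $\chi$ as a function on $\HH_L/\Gamma$, and denote its integral by $m$.
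By Proposition~\ref{prop:step}, we have $m>0$ and $M_{2r}\chi\ge\frac34\chi$. We put
\[
\lambda:=2e^{-r/2}=2\,(100\rho)^{-1/4}.
\]
Since $100\rho>256$, we have $\lambda<1/2$.
Proposition~\ref{prop:gap}, applied to $\chi-m$, gives
\[
\tfrac34\,m\le(M_{2r}\chi,\chi)\le m^2+\lambda\,(m-m^2).
\]
Thus $3/4\le m+\lambda(1-m)$, which implies $m>1/2$.
Two chambers in different $\Gamma$-orbits would therefore give two disjoint subsets of $\HH_L/\Gamma$,
each of volume greater than $1/2$. This is impossible.
\qed

\section{Corners of chambers and a uniform bound}\label{sec:corners}
In Section~\ref{subsec:corners}, we apply Theorem~\ref{thm:main} to an intersection of hyperplanes.
In Section~\ref{subsec:uniform}, we treat the lattices that Theorem~\ref{thm:main} does not cover.

\subsection{Corners}\label{subsec:corners}
Let $L$ be a hyperbolic lattice of rank $\rho$, and let $\Sigma$ be a subset of $\Sigma_B(L)$.
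Let $\bv=(v_1,\dots,v_\mu)$ be a sequence of linearly independent vectors of $\Sigma$ that generate a negative-definite sublattice $R$.
Its orthogonal complement $K$ in $L$ is hyperbolic, with the positive cone $\PPP_K:=\PPP_L\cap(K\otimes\RR)$.
Let $\pr\colon L\to K\otimes\QQ$ be the orthogonal projection. We put
\[
\Sigma_R:=\set{\pr(v)}{v\in\Sigma,\;\;\intf{\pr(v),\pr(v)}<0}.
\]
Since $R$ is negative-definite, we have $\Sigma_R\subset\Sigma_B(\pr(L))$.
If $v\in\Sigma$ is not in $R\otimes\QQ$, then $\intf{\,\cdot\,,v}$ has a constant nonzero sign on each $\Sigma_R$-chamber in $\PPP_K$.

\begin{definition}
A $\Sigma$-chamber $D$ \emph{has a corner at $\bv$} if there is a point $p\in\PPP_K$
in a neighborhood of which $D$ is defined by the inequalities $\intf{x,v_i}>0$ for $i=1,\dots,\mu$.
We denote the set of such chambers by $\DDD(\bv)$.
\end{definition}

\begin{lemma}\label{lem:corner}
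Let $G$ be a group of isometries that preserves $\PPP_L$ and $\Sigma$, and fixes each $v_i$.
Then the number of $G$-orbits in $\DDD(\bv)$ is at most the number of $G$-orbits of $\Sigma_R$-chambers.
\end{lemma}

\begin{proof}
Let $D\in\DDD(\bv)$.
The points $p$ in the definition form an open subset of $\PPP_K$, so we can choose $p$ in a $\Sigma_R$-chamber $f$.
Let $\eta\in R\otimes\QQ$ be the vector with $\intf{\eta,v_i}=1$ for all $i$.
Then $p+\varepsilon\eta\in D$ for small $\varepsilon>0$.
Hence the sign of $v\in\Sigma$ on $D$ is the sign of $\intf{\eta,v}$ if $v\in R\otimes\QQ$, and is its sign on $f$ otherwise.
Thus $f$ determines $D$, by a rule that commutes with $G$.
\end{proof}

\begin{proposition}\label{prop:corner}
Suppose that $\disc L>\Delta(\rho,B)$ and $\rho-\mu\ge3$.
Let $\Gamma$ be a congruence subgroup of $\Spin(L\otimes\QQ)$ that preserves $\Sigma$.
Then $\Gamma\cap\Spin(K\otimes\QQ)$ acts transitively on $\DDD(\bv)$.
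\end{proposition}

\begin{proof}
Let $\overline R$ be the primitive closure of $R$ in $L$.
Hadamard's inequality gives $\disc\overline R\le\disc R\le B^\mu$. Therefore
\[
\disc\pr(L)=\frac{\disc L}{\disc\overline R}>(10^6\rho^3)^\rho B^{\rho-\mu}\ge\Delta(\rho-\mu,B).
\]
We apply Theorem~\ref{thm:main} to $\pr(L)$, $\Sigma_R$ and $\Gamma\cap\Spin(K\otimes\QQ)$, and then use Lemma~\ref{lem:corner}.
\end{proof}

\subsection{A uniform bound}\label{subsec:uniform}
Let $\Lambda$ be an integral lattice.
Let $G\subset\OG(\Lambda)$ be a subgroup of finite index that contains the image of a congruence subgroup of $\Spin(\Lambda\otimes\QQ)$.
We fix a positive integer $N$ such that $g^N\in G$ for all $g\in\OG(\Lambda)$.
For a primitive hyperbolic sublattice $L\subset\Lambda$,
let $G_L$ be the group of elements of $G$ that act trivially on $L^\perp$ and preserve $\PPP_L$.

\begin{proposition}\label{prop:uniform}
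For each positive integer $B$, there is a constant $c(\Lambda,G,B)$ such that,
for every primitive hyperbolic sublattice $L\subset\Lambda$,
the number of $G_L$-orbits of $\Sigma_B(L)$-chambers is at most $c(\Lambda,G,B)$.
\end{proposition}

\begin{proof}
Let $\rho$ be the rank of $L$. If $\rho=1$, there is only one chamber.
If $\rho\ge3$ and $\disc L>\Delta(\rho,B)$, there is only one orbit by Theorem~\ref{thm:main}.

Suppose that $\rho\ge3$ and $\disc L\le\Delta(\rho,B)$.
There are finitely many such $L$ up to isometry.
Let $\widetilde\OG(L)$ be the group of isometries of $L$ that preserve $\PPP_L$ and act trivially on $L^\vee/L$.
By reduction theory~\cite[Chapter~II]{AMRT}, the cone $\PPP_L$ is covered by the $\widetilde\OG(L)$-translates
of a rational polyhedral cone $\Pi$ contained in the closure of $\PPP_L$.
Only finitely many hyperplanes $(v)^\perp$ with $v\in\Sigma_B(L)$ meet $\Pi$, by~\cite[Proposition~3.4]{MY}.
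Hence $\widetilde\OG(L)$ has finitely many orbits of chambers, and their number depends only on $B$ and the isometry class of $L$.
Each element of $\widetilde\OG(L)$ extends to $\Lambda$ by the identity on $L^\perp$.
Those extensions that lie in $G_L$ form a subgroup of index at most $[\OG(\Lambda):G]$.
This gives the required bound.

Finally, suppose that $\rho=2$.
We identify $\HH_L$ with $\RR$, so that each $v\in\Sigma_B(L)$ defines a point $p_v\in\RR$.
The translations induced by $G_L$ form a group $\ell\ZZ$ with $\ell\ge0$.
We divide $\Sigma_B(L)$ into at most $B^5$ classes, according to the value $b:=-\intf{v,v}$ and the residue of $v$ modulo $b^2L$.
Let $v$ and $v'$ be in the same class, and let $s_v$ and $s_{v'}$ be the corresponding reflections of $\Lambda\otimes\QQ$.
Then $bs_v$ and $bs_{v'}$ are endomorphisms of $\Lambda$ that are congruent modulo $b^2$. Hence
\[
s_{v'}s_v=1+b^{-2}(bs_{v'}-bs_v)(bs_v)
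\]
belongs to $\OG(\Lambda)$, and $(s_{v'}s_v)^N\in G_L$.
This means that $2N(p_v-p_{v'})\in\ell\ZZ$.
Therefore the points $p_v$ in one class lie in at most $2N$ orbits of $G_L$.
Each point $p_v$ bounds two chambers, so there are at most $4NB^5$ orbits of chambers.
\end{proof}

\section{Configurations of smooth rational curves}\label{sec:K3}
In this section, $X$ is a complex projective $K3$ surface.
We put $H_X:=H^2(X,\ZZ)$, and denote the transcendental lattice by $T_X$.
Let $\PPP_X\subset S_X\otimes\RR$ be the positive cone that contains the ample cone $\AAA_X$,
and let $\Sigma$ be the set of $(-2)$-vectors of $S_X$.

We use the following standard facts; see~\cite[Chapters~7 and~8]{HuybrechtsK3}.
The cone $\AAA_X$ is a $\Sigma$-chamber, and its walls are defined by the smooth rational curves.
The Weyl group generated by the reflections in $\Sigma$ acts transitively on the $\Sigma$-chambers, and trivially on $A_X$.
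By the Torelli theorem, a Hodge isometry of $H_X$ that preserves $\AAA_X$ is induced by an automorphism.

\subsection{Proof of Theorem~\ref{thm:K3}}\label{subsec:proofK3}
Let $\CCC=(C_1,\dots,C_\mu)$ be a configuration.
We use the notation of Section~\ref{subsec:corners} with $L=S_X$ and $\bv=\CCC$.

We first check that $\AAA_X\in\DDD(\CCC)$, following~\cite[Section~5.3]{ShimadaAF}.
Let $a$ be an ample class, and put $p:=\pr(a)\in\PPP_K$.
The inverse of a Cartan matrix has non-negative entries, and hence $p=a+\sum t_iC_i$ with $t_i\ge0$.
Thus $\intf{p,C}>0$ for every smooth rational curve $C$ other than the $C_i$.
By local finiteness, the cone $\AAA_X$ is defined near $p$ by the inequalities $\intf{x,C_i}>0$.

Let $\CCC'$ be Hodge equivalent to $\CCC$.
We choose a Hodge isometry $g'$ that preserves $\PPP_X$ and maps $\CCC'$ to $\CCC$.
Since $\AAA_X\in\DDD(\CCC')$, we have $\AAA_X^{g'}\in\DDD(\CCC)$.

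We prove (1). Suppose that $\mu\le\rho-3$.
Let $\Gamma$ be the stabilizer of $H_X$ in $\Spin(S_X\otimes\QQ)$.
By Proposition~\ref{prop:corner}, there is an isometry $h$ of $H_X$
that fixes $T_X$ pointwise, fixes each $C_i$, and satisfies $\AAA_X^{g'h}=\AAA_X$.
If $\mu=\rho-1$, then $\PPP_K$ is a ray and $\DDD(\CCC)$ has one element by Lemma~\ref{lem:corner}, so we can take $h=1$.
In both cases, $g'h$ is induced by an automorphism, and it maps $\CCC'$ to $\CCC$.
We note for later use that $g'h$ and $g'$ agree on $T_X$.

We prove (2). We take $\Lambda=H_X$ and $G=\OG(H_X)$ in Proposition~\ref{prop:uniform}.
Since $\disc R\le2^{19}$, the vectors of $(\disc R)\,\Sigma_R$ belong to $\Sigma_B(K)$ with $B=2^{39}$.
Thus the $\Sigma_B(K)$-chambers subdivide the $\Sigma_R$-chambers.
By Lemma~\ref{lem:corner}, the group $G_K$ has at most $c:=c(\Lambda,G,2^{39})$ orbits in $\DDD(\CCC)$,
and $c$ is an absolute constant.
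Let $(\CCC'',g'')$ be another pair chosen in the same way as $(\CCC',g')$.
If $\AAA_X^{g'h}=\AAA_X^{g''}$ for some $h\in G_K$, then $g'hg''^{-1}$ is induced by an automorphism, and it maps $\CCC'$ to $\CCC''$.
Hence the class of $\CCC$ contains at most $c$ orbits.
\qed

\subsection{Glue groups}
Let $R_\tau$ be the negative-definite root lattice of type $\tau$, with its numbered simple roots,
and put $A_\tau:=R_\tau^\vee/R_\tau$.
A configuration $\CCC$ of type $\tau$ defines an embedding $\iota\colon R_\tau\to S_X$.

\begin{definition}\label{def:glue}
The \emph{glue group} of $\CCC$ is the subgroup
\[
\GGG(\CCC):=\set{(x\bmod R_\tau,\;\iota(x)\bmod S_X)}{x\in R_\tau^\vee,\;\;\iota(x)\in S_X^\vee}
\]
of $A_\tau\oplus A_X$.
\end{definition}

The glue group is the graph of a homomorphism from a subgroup of $A_\tau$ to $A_X$ that preserves the discriminant forms.
The following lemma is an application of Nikulin's theory~\cite{Nikulin79}, and needs no assumption on $\disc S_X$.

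\begin{lemma}\label{lem:glue}
Suppose that $\rho-\mu\ge12$, and let $\CCC$ and $\CCC'$ be configurations of type $\tau$ with $\GGG(\CCC)=\GGG(\CCC')$.
Then there is an isometry of $H_X$ that is the identity on $T_X$, preserves $\PPP_X$, and maps $\CCC$ to $\CCC'$.
\end{lemma}

\begin{proof}
Let $P$ be the primitive closure of $\iota(R_\tau)\oplus T_X$ in $H_X$, and let $K$ be its orthogonal complement.
We define $\iota'$, $P'$ and $K'$ in the same way from $\CCC'$.
The unimodular lattice $H_X$ identifies $A_X$ with $T_X^\vee/T_X$.
Under this identification, $P$ is the overlattice of $R_\tau\oplus T_X$ that corresponds to $\GGG(\CCC)$.
Hence $\iota(x)+y\mapsto\iota'(x)+y$, where $y\in T_X$, extends to an isometry $\varphi\colon P\to P'$.

The lattices $K$ and $K'$ are even and hyperbolic of rank $\rho-\mu\ge12$.
Their discriminant forms are the negatives of those of $P$ and $P'$, so they are in the same genus.
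The group $K^\vee/K$ is generated by at most $\operatorname{rank}P=22-(\rho-\mu)\le\operatorname{rank}K-2$ elements.
By~\cite[Theorem~1.14.2]{Nikulin79}, the genus of $K$ therefore consists of one class,
and every automorphism of the discriminant form of $K$ is induced by an isometry of $K$.
Consequently, $\varphi$ extends to an isometry $g$ of $H_X$.

It remains to adjust the positive cone.
For each prime $p$, the lattice $K\otimes\ZZ_p$ has an even unimodular orthogonal summand of rank at least $2$, and hence represents $2$.
So does $K\otimes\RR$.
Thus some lattice in the genus of $K$ represents $2$ (see~\cite[Chapter~9]{Cassels}),
and so $K$ contains a vector of square-norm $2$.
The reflection in this vector fixes $P$ pointwise and interchanges $\PPP_X$ and $-\PPP_X$.
We compose $g$ with it if necessary.
\end{proof}

\subsection{Proofs of Corollaries~\ref{cor:glue} and~\ref{cor:rats}}
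\begin{proof}[Proof of Corollary~\ref{cor:glue}]
The group $A_X$ is generated by at most $20$ elements, so it has at most $|A_\tau|^{20}$ elements killed by $|A_\tau|$.
There are finitely many possibilities for $\tau$.
Hence the number of glue groups is bounded by an absolute constant,
and the first assertion follows from Lemma~\ref{lem:glue} and Theorem~\ref{thm:K3}~(2).

An automorphism is symplectic if and only if it acts trivially on $T_X$.
In that case it acts trivially on $A_X$, and so it does not change glue groups.
The converse follows from Lemma~\ref{lem:glue} and the proof of Theorem~\ref{thm:K3}~(1),
where the automorphism agrees with the given isometry on $T_X$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:rats}]
For $v\in\Sigma$, we put $a(v):=v/2\bmod S_X$ if $v/2\in S_X^\vee$, and $a(v):=0$ otherwise.
The first case occurs exactly when $\ZZ v$ is an orthogonal summand of $S_X$, and then $a(v)\in Q_X$.
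The glue group of a smooth rational curve $C$ carries the same information as $a(C)$.
By Corollary~\ref{cor:glue}, the map $a$ induces an $\Aut(X)$-equivariant injection
from the set of orbits of smooth rational curves under symplectic automorphisms to $\{0\}\cup Q_X$.
It suffices to show that this injection is surjective.

The group $A_X$ is generated by at most $22-\rho\le\rho-3$ elements.
Hence $S_X=U\oplus S'$ by~\cite[Corollary~1.13.5]{Nikulin79},
where $U$ has a basis $u_1,u_2$ of isotropic vectors with $\intf{u_1,u_2}=1$.
We have $a(u_1-u_2)=0$.
Let $x\in S'^\vee$ represent an element of $Q_X$, so that $\intf{x,x}=-1/2+2k$ with $k\in\ZZ$.
Then $v:=2(x+u_1-ku_2)$ belongs to $\Sigma$, and $a(v)$ is the class of $x$.
Finally, every $v\in\Sigma$ is mapped to the class of a smooth rational curve by the Weyl group, and this does not change $a(v)$.
\end{proof}

\section{Birational models of hyperk\"ahler manifolds}\label{sec:HK}
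In Section~\ref{subsec:Kahler}, we express the number of models as a number of orbits of chambers.
We then prove Theorems~\ref{thm:HK} and~\ref{thm:models}.

\subsection{K\"ahler chambers}\label{subsec:Kahler}
Let $X$ be a hyperk\"ahler manifold with $b_2(X)\ge5$.
This condition holds automatically when $X$ is projective with $\rho\ge3$.
We put $\Lambda:=H^2(X,\ZZ)$.
Let $\Mon(X)\subset\OG(\Lambda)$ be the monodromy group,
and let $\MonH(X)$ be its subgroup of Hodge isometries, the \emph{Hodge monodromy group}.
A class $v\in S_X$ of negative square-norm is an \emph{MBM class} if some $\MonH(X)$-translate of $v^\perp$
supports a wall of the K\"ahler cone of a hyperk\"ahler manifold bimeromorphic to $X$.
Let $\Sigma_X$ be the set of primitive MBM classes in $S_X$.
The hyperplanes orthogonal to $\Sigma_X$ divide the positive cone in $H^{1,1}(X,\RR)$ into \emph{K\"ahler chambers}.
We use the following results.
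\begin{enumerate}
\item[(H1)] (\cite[Theorem~6.2]{AV15}.)
The K\"ahler chambers are exactly the $\MonH(X)$-translates of the pull-backs of K\"ahler cones
under bimeromorphic maps from $X$ to hyperk\"ahler manifolds.
\item[(H2)] (\cite[Theorem~3.17]{AV20}.)
There is an integer $B$, depending only on the deformation class, such that $\intf{v,v}\ge-B$ for all $v\in\Sigma_X$.
\item[(H3)] (\cite[Theorems~1.3 and~3.1]{Markman}.)
A bimeromorphic map of hyperk\"ahler manifolds induces a Hodge isometry on $H^2$ that is a parallel transport operator.
A Hodge isometry that is a parallel transport operator is induced by an isomorphism
if and only if it maps some K\"ahler class to a K\"ahler class.
\item[(H4)] (\cite{Verbitsky}; see also~\cite[Theorem~8.2]{BL}.)
The group $\Mon(X)$ has finite index in $\OG(\Lambda)$.
\item[(H5)] (The congruence subgroup property; \cite[Section~11]{Kneser} and~\cite{PR}.)
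If $V$ is a quadratic space over $\QQ$ of signature $(3,k)$ with $k\ge2$,
then every subgroup of finite index in a congruence subgroup of $\Spin(V)$ is a congruence subgroup.
\end{enumerate}

By (H1) and (H3), the models of $X$ correspond bijectively to the $\MonH(X)$-orbits of K\"ahler chambers.

Suppose that $X$ is projective.
Then the orthogonal complement of $S_X$ in $H^{1,1}(X,\RR)$ is negative-definite.
Hence the orthogonal projection to $S_X\otimes\RR$ gives an equivariant bijection
from the K\"ahler chambers to the $\Sigma_X$-chambers of the hyperbolic lattice $S_X$.
The K\"ahler cone corresponds to the ample cone $\AAA_X$.

By (H4) and (H5), the group $\Mon(X)$ contains the image of a congruence subgroup of $\Spin(\Lambda\otimes\QQ)$.
For projective $X$, let $\Gamma$ be the intersection of this congruence subgroup with $\Spin(S_X\otimes\QQ)$.
It acts trivially on the transcendental lattice.
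Therefore it acts through $\MonH(X)$, and preserves $\Sigma_X$.

\subsection{Proofs of Theorem~\ref{thm:HK} and Corollary~\ref{cor:Torelli}}
\begin{proof}[Proof of Theorem~\ref{thm:HK}]
By (H2) and Theorem~\ref{thm:main}, the group $\Gamma$ acts transitively on the $\Sigma_X$-chambers.
Hence $X$ has only one model, which proves (1).

We prove (2).
A vector $v\in\Sigma_X$ is an inward normal vector of a wall of $\AAA_X$ if and only if $\AAA_X\in\DDD(v)$.
For any $v\in\Sigma_X$, the set $\DDD(v)$ is nonempty, as we see by looking at a general point of $(v)^\perp$.
An element of $\Gamma$ that maps a member of $\DDD(v)$ to $\AAA_X$ maps $v$ to an inward normal vector.
This proves existence.

Suppose that $v$ and $v'$ are inward normal vectors, and that $v'^g=v$ with $g\in\MonH(X)$.
Then $\AAA_X$ and $\AAA_X^g$ belong to $\DDD(v)$.
By Proposition~\ref{prop:corner} with $\mu=1$, there is $h\in\Gamma$ such that $v^h=v$ and $\AAA_X^{gh}=\AAA_X$.
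By (H3), the isometry $gh$ is induced by an automorphism, and it maps $v'$ to $v$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:Torelli}]
For these values of $n$, a Hodge isometry implies that $X$ and $Y$ are bimeromorphic, by~\cite[Section~9]{Markman}.
A primitive class in $H_2$ generating a negative extremal ray of a manifold of $K3^{[n]}$-type
has square-norm at least $-(n+3)/2$, by~\cite{BHT} and~\cite{Mongardi}.
The discriminant group of $\Lambda$ has order $2n-2$.
Hence we can take $B=(2n-2)^2(n+3)/2$ in (H2), and Theorem~\ref{thm:HK} applies.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:models}}
The pair $(\Lambda,\Mon(X))$ depends, up to isomorphism, only on the deformation class.
If $X$ is projective, we apply Proposition~\ref{prop:uniform} with $G=\Mon(X)$ and $L=S_X$.
We have $G_L\subset\MonH(X)$, and the $\Sigma_B(S_X)$-chambers subdivide the $\Sigma_X$-chambers.
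Hence $X$ has at most $c(\Lambda,G,B)$ models.

Suppose that $X$ is not projective.
Then $S_X$ is negative semi-definite by Huybrechts' projectivity criterion~\cite{HuybrechtsHK}, and its radical has rank at most $1$.
The quotient by the radical is an integral negative-definite lattice.
Distinct vectors in it are at distance at least $1$, so it contains at most
\[
k_0:=(2\sqrt B+1)^{b_2(X)}
\]
vectors of square-norm at least $-B$.
If the radical is zero, there are at most $2^{k_0}$ K\"ahler chambers.

Suppose that the radical is $\ZZ f$ with $f\ne0$.
We choose $v_1,\dots,v_k\in\Sigma_X$ with $k\le k_0$ such that every element of $\Sigma_X$ is of the form $v_i+jf$ with $j\in\ZZ$.
After changing the sign of $f$ if necessary,
each K\"ahler chamber contains a point $x$ with $\intf{x,f}=1$ and $\intf{x,v_i}\notin\ZZ$ for all $i$.
The chamber is determined by the $k$ integers $\lfloor\intf{x,v_i}\rfloor$.

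For $a\in2S_X$, the Eichler transvection
\[
e_a\colon\; y\;\mapsto\; y+\intf{y,f}\,a-\intf{y,a}\,f-\tfrac12\intf{a,a}\intf{y,f}\,f
\]
is a Hodge isometry of $\Lambda$, and we have $e_a^N=e_{Na}$.
With $N$ as in Section~\ref{subsec:uniform}, it follows that $e_a\in\MonH(X)$ for all $a\in2NS_X$.
This isometry preserves $\intf{x,f}$, and adds $\intf{a,v_i}$ to $\intf{x,v_i}$.

We fix a point $x_0$ with $\intf{x_0,f}=1$.
The linear form $\intf{x-x_0,\,\cdot\,}$ vanishes on $f$, and $S_X/\ZZ f$ is definite.
Hence there are real numbers $t_1,\dots,t_k$ such that
\[
\intf{x-x_0,v_i}=\sum_jt_j\intf{v_j,v_i}\qquad(i=1,\dots,k).
\]
Applying $e_a$ for a suitable $a\in\sum_j2N\ZZ v_j$, we can assume that $|t_j|\le N$ for all $j$.
Then $|\intf{x-x_0,v_i}|\le kNB$ for all $i$.
Therefore there are at most $(2kNB+2)^k$ orbits of K\"ahler chambers.
\qed

\section{Examples}\label{sec:examples}

\subsection{The Ap\'ery--Fermi $K3$ surface}
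We put
\[
M_n:=U\oplus E_8(-1)\oplus E_8(-1)\oplus\intf{-2n}.
\]
Suppose that $S_X\cong M_n$.
The unique element of order $2$ in $A_X$ has square-norm $-n/2$.
Hence, for $2n>\Delta(19,2)$, Corollary~\ref{cor:rats} says that $\Aut(X)$ has two orbits of smooth rational curves
if $n\equiv1\bmod4$, and one orbit otherwise.

The Ap\'ery--Fermi $K3$ surface has $S_X\cong M_6$, which is far below our bound.
Here $A_X\cong\ZZ/12\ZZ$, and its elements of order $2$, $3$, $4$ have square-norms $-1$, $-4/3$, $-3/4$ modulo $2$.
For $\mu\le4$, the lattice $\iota(R_\tau)$ is primitive in $S_X$.
Indeed, the only possible proper even overlattice is $D_4\supset4A_1$,
and it cannot occur because a $(-2)$-vector in $\iota(R_\tau)\otimes\QQ$ is, up to sign, an effective divisor supported on $\CCC$.
Thus a glue group is the graph of an isometry between a subgroup of $A_\tau$ and a subgroup of $A_X$.
Elements of order $6$ or $12$ in $A_X$ have square-norm $-1/3$ or $-1/12$, and these values do not occur in $A_\tau$.

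Table~\ref{table:AF} gives the number of such graphs up to symmetries of the Dynkin diagram.
By Lemma~\ref{lem:glue}, this is an upper bound for the number of Hodge equivalence classes of unordered configurations.
The table also gives the number of $\Aut(X)$-orbits of unordered configurations, taken from~\cite[Theorem~1.2]{ShimadaAF}.
The two numbers agree for eleven of the twelve types.
For $A_1+A_3$ there are at most three classes but nine orbits.
Hence Theorem~\ref{thm:K3}~(1) is false without a hypothesis on the discriminant.

\begin{table}[ht]
\[
\begin{array}{lcc}
\tau&\text{glue groups}&\text{orbits}\\
\hline
A_1&1&1\\
2A_1&2&2\\
A_2&1&1\\
3A_1&2&2\\
A_1+A_2&1&1\\
A_3&3&3
\end{array}
\qquad
\begin{array}{lcc}
\tau&\text{glue groups}&\text{orbits}\\
\hline
4A_1&2&2\\
2A_1+A_2&2&2\\
A_1+A_3&3&9\\
2A_2&2&2\\
A_4&1&1\\
D_4&2&2
\end{array}
\]
\caption{Glue groups and orbits on the Ap\'ery--Fermi $K3$ surface}\label{table:AF}
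\end{table}

\subsection{Chambers in rank $2$}
We show that the excluded ranks give counterexamples with arbitrarily large discriminant.

\begin{lemma}\label{lem:ranktwo}
Let $L$ be a hyperbolic lattice of rank $2$, and let $\Sigma\subset\Sigma_B(L)$.
Let $G$ be a group of isometries preserving $\PPP_L$ and $\Sigma$.
Suppose that $G$ contains a reflection and acts transitively on the $\Sigma$-chambers.
Then $G$ contains the reflection in every $v\in\Sigma$.
\end{lemma}

\begin{proof}
Let $p\in\HH_L\cong\RR$ be the point defined by $v$,
and let $g\in G$ map the chamber on the left of $p$ to the chamber on the right of $p$.
If $g$ is a reflection, then its center is $p$.
Otherwise $g$ is a translation by some $\ell>0$, and the end points of the chambers form the set $p+\ell\ZZ$.
The center of a reflection in $G$ then lies in $p+(\ell/2)\ZZ$.
Composing this reflection with a power of $g$, we obtain the reflection with center $p$.
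\end{proof}

\begin{example}
Let $k\ge2$ be an integer with $k\not\equiv1\bmod3$, and put $n:=k^2+k+1$.
Let $X$ be a $K3$ surface with $S_X=U\oplus\ZZ w$, where $\intf{w,w}=-2n$.
We can assume that $u_1-u_2$ is the class of a smooth rational curve $C$, so that $\mu=1=\rho-2$.
The orthogonal complement $K$ of $C$ is generated by $h:=u_1+u_2$ and $w$.

Let $G$ be the group of Hodge isometries that preserve $\PPP_X$ and fix $C$.
It contains the isometry that is $1$ on $U$ and $-1$ on $U^\perp\subset H_X$, and this acts on $K$ as a reflection.
The $(-2)$-vector $(k+1)u_1+ku_2+w$ projects to $z/2$, where $z:=(2k+1)h+2w$ is primitive of square-norm $-6$.
Since $\intf{h,z}=2(2k+1)$ is prime to $3$, the reflection in $z$ does not preserve $K$.
By Lemma~\ref{lem:ranktwo}, the group $G$ is not transitive on the $\Sigma_R$-chambers.

For $\mu=1$, these chambers correspond bijectively to the members of $\DDD(C)$.
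Hence some $D\in\DDD(C)$ is not in the $G$-orbit of $\AAA_X$.
Let $g$ be the element of the Weyl group with $D^g=\AAA_X$.
Then $C^g$ is a smooth rational curve that is Hodge equivalent to $C$.
No automorphism $\gamma$ maps $C^g$ to $C$, because $g\gamma$ would be an element of $G$ mapping $D$ to $\AAA_X$.
\end{example}

\begin{example}
This example is a special case of the analysis of Hilbert squares in~\cite{DM}.
Let $k\ge1$ be an integer with $k\not\equiv2\bmod5$.
Let $X$ be the Hilbert square of a $K3$ surface whose Picard group is generated by a class $h$ of square-norm $2(k^2+k-1)$.
Then $S_X=\ZZ h\oplus\ZZ e$ with $\intf{e,e}=-2$, and the reflection in $e$ belongs to $\MonH(X)$.
The class $v:=2h-(2k+1)e$ has square-norm $-10$ and divisibility $2$ in $H^2(X,\ZZ)$, so it is an MBM class~\cite{Mongardi}.
Since $\intf{e,v}=2(2k+1)$ is prime to $5$, the reflection in $v$ does not preserve $S_X$.
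By Lemma~\ref{lem:ranktwo}, the manifold $X$ has at least two models.
\end{example}

\end{document}
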